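\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\SDP}{SDP}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\dist}{dist}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem*{remark}{Remark}

\begin{document}
\title{Spectral gap in irregular random graphs and applications}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a form of Alon's spectral gap conjecture for random graphs with any bounded, multi-type degree distribution, and for every matrix built from the graph by a local rule. The spectrum and the extreme eigenvalues converge to those of the same rule acting on functions of the limiting Galton--Watson tree. The proof inserts the edges one at a time and controls a single resolvent moment, with no path counting. As an application, we identify the limiting value of the max-cut and bisection semidefinite programs on sparse Erd\H{o}s--R\'enyi graphs and stochastic block models. On Erd\H{o}s--R\'enyi graphs, local algorithms solve these programs asymptotically optimally.
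\end{abstract}
\maketitle

\section{Introduction}

The spectrum of a random $d$-regular graph is almost that of the infinite $d$-regular tree. Alon \cite{Alon} conjectured, and Friedman \cite{Friedman} proved, that all eigenvalues other than $d$ lie within $o(1)$ of $[-2\sqrt{d-1},2\sqrt{d-1}]$. Bordenave \cite{Bordenave} found a second proof. Brito, Dumitriu and Harris \cite{BDH} proved the analogue for bipartite biregular graphs, and applied it to community detection, codes and matrix completion. Bordenave and Collins \cite{BC} treated every matrix polynomial in a random lift of a fixed graph. Their result now has a proof by the polynomial method \cite{CGTV}, which has also been applied to degree regular block models \cite{DRBM}. For regular graphs even the edge fluctuations are known \cite{HMY}.

In all of these models the universal cover is one fixed tree. Many graphs in the applications are not of this kind: Erd\H{o}s--R\'enyi graphs, stochastic block models and the Tanner graphs of irregular codes all have random local structure. For such graphs, sharp spectral results have been proved for particular matrices, most notably the non-backtracking matrix \cite{BLM,SM}.

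In this paper we prove a sharp result for all local matrices at once (Theorem~\ref{thm:main}). It says that \emph{every outlier is local}. An eigenvalue beyond the spectra of the possible covering trees can occur only if its eigenvector is close to a function of the neighborhood of a vertex.

This generality is what is needed to analyze semidefinite programs (SDPs), because the optimal dual certificate is not known in advance. Fan and Montanari \cite{FM} asked how well local algorithms solve the bisection SDP on an Erd\H{o}s--R\'enyi graph of average degree $d>1$, and obtained an approximation factor $2d^2/(2d^2+d-1)$. We show that the factor is $1$ for every $d$ (Corollary~\ref{cor:sbm}).

\subsection{The typed configuration model}

Fix $\Delta\ge2$, a finite set of \emph{colors} with an involution $c\mapsto\bar c$, and a finite set of \emph{types}. The involution may have fixed points. Each type is assigned an ordered list of at most $\Delta$ colors, and every color appears in some list. Take $n$ vertices, $n_\tau$ of them of type $\tau$, where $n_\tau/n\to p_\tau>0$.

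A vertex has one half edge for each entry of its list. The position of the entry is called the \emph{port} of the half edge. A \emph{configuration} is a perfect matching of the half edges in which color $c$ is always matched with color $\bar c$. We assume that configurations exist, and write $G\sim\mathcal G(n,p)$ for a uniformly random one, viewed as a multigraph.

The probability that $G$ is simple is bounded away from zero; see \cite{BCap}. Hence every statement that holds asymptotically almost surely (a.a.s.) also holds for the uniform simple graph.

One color gives the graph with a prescribed degree distribution. Two opposite colors give the bipartite graph with prescribed left and right degree distributions. Biregular graphs, random lifts and the frame graphs of \cite{BDH} are cases in which the color of a half edge determines the type of its vertex.

\subsection{Irregular graphs versus lifts}

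In a lift, the functions that are constant on fibers form an invariant subspace of bounded dimension. This subspace carries the trivial eigenvalues, and one can project it away. In an irregular graph, the adjacency matrix sends the constant function to the degree, the degree to the sum of the neighboring degrees, and so on. In general the process does not stop. We therefore replace the base graph by the space of all functions of the limiting tree, that is, by its Bernoulli graphing \cite{HLS}.

\subsection{Structure of the paper}

Section~\ref{sec:local} defines local operators, and Section~\ref{sec:main} states the main result. After the preliminaries of Section~\ref{sec:prelim}, the proof is given in Section~\ref{sec:proof}. Sections~\ref{sec:sdp} and~\ref{sec:comm} contain the applications.

Several ingredients have well-known antecedents. The Bethe operator below is the matrix in the weighted Ihara--Bass formula \cite{WF}, also called the Bethe Hessian \cite{SKZ}. Conditioning on neighborhoods follows Bordenave and Caputo \cite{BCap}, and our reduction to range one is a form of linearization \cite{HT}. Controlling low-rank updates by a resolvent potential goes back to the barrier method \cite{BSS}. Resolvent moments are used in \cite{BBvH}, and related deterministic constructions of Ramanujan and near-Ramanujan graphs appear in \cite{OpenAI,WLZ}. For lifts, SDP values were deduced from \cite{BC} by duality in \cite{MOSW}.

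\section{Local operators}\label{sec:local}

An \emph{admissible tree} is a finite or infinite tree of typed vertices in which every half edge is matched, color $c$ with color $\bar c$. The universal cover of each component of a configuration is admissible.

The random rooted tree $(T,o)$ is built as follows. The root has type $\tau$ with probability $p_\tau$. Independently, each unmatched half edge of color $c$ is attached to port $i$ of a new vertex of type $\tau$. The pair $(\tau,i)$ is chosen among those of color $\bar c$ with probability proportional to $p_\tau$. Every ball of an admissible tree occurs around $o$ with positive probability.

We give every vertex and every edge of $T$ and of $G$ an independent uniform \emph{label} in $[0,1]$. Let $\Omega$ be the probability space of labeled rooted trees, and let $\cH=L^2(\Omega;\R^r)$. A \emph{local function} is a bounded measurable function of the labeled ball of some fixed radius around the root. Local functions are dense in $\cH$. We evaluate a local function at a vertex of $G$ by passing to the universal cover.

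We use two standard facts \cite{AL,BCap}. The first is local convergence: for each local function $f$,
\begin{equation}\label{eq:lln}
\frac1n\sum_{v}f(v)\longrightarrow \E f\qquad\text{in probability.}
\end{equation}
The second is the mass transport principle $\E\sum_y\phi(T,o,y)=\E\sum_y\phi(T,y,o)$.

\begin{definition}
A \emph{kernel} $X$ of range $R$ and size $r$ assigns a real $r\times r$ matrix $X_T(x,y)$ to each pair of vertices of each unlabeled admissible tree. The assignment is bounded, measurable and invariant under isomorphisms, and it vanishes when $\dist(x,y)>R$. The kernel is \emph{local} if $X_T(x,y)$ is determined by the ball of some fixed radius around $x$ and the position of $y$ in it. Rectangular kernels are defined in the same way.
\end{definition}

Examples of local kernels are the adjacency matrix, the Laplacians, and any polynomial in these and in diagonal matrices of neighborhood statistics.

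\subsection{Connecting the graph and the tree}

A kernel acts as an operator $X_T$ on $\ell^2(T;\R^r)$. It also acts on $\cH$, by
\[
(X_\infty f)(T,o)=\sum_y X_T(o,y)f(T,y).
\]
A local kernel gives in addition a matrix $X_G$. Its block $X_G(u,v)$ is the sum of $X(\tilde u,\tilde v)$ over all lifts $\tilde v$ of $v$ to the universal cover, for one fixed lift $\tilde u$ of $u$.

These three constructions respect sums, products and transposes, which we denote by $*$. By the Schur test, all three norms are at most $\Delta^{R+1}\sup\|X_T(x,y)\|$. For a local kernel $X$ and local functions $f,g$, \eqref{eq:lln} gives
\begin{equation}\label{eq:lln2}
n^{-1}\ip{f}{X_Gg}\longrightarrow\ip{f}{X_\infty g}\qquad\text{in probability.}
\end{equation}

For a symmetric local kernel put
\[
\rho(X)=\sup\{\max\sigma(X_T):T\text{ admissible}\}.
\]
For a bounded self-adjoint operator $Q$, let $\lambda_j(Q)$ be the supremum, over $j$-dimensional subspaces, of the smallest Rayleigh quotient. For a matrix, this is the $j$th largest eigenvalue.

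\begin{lemma}\label{lem:signs}
Let $X$ be a symmetric kernel, and suppose that $\max\sigma(X_T)>a$ with positive probability. Then $\cH$ has an infinite-dimensional subspace, orthogonal to the constants, on which $\ip f{X_\infty f}\ge a\|f\|^2$. If $X$ is local, this applies to every $a<\rho(X)$.
\end{lemma}

\begin{proof}
For some $h$, with positive probability there is a unit vector $\psi$, supported within distance $h$ of $o$, such that $\ip\psi{X_T\psi}>a$. Choose such a vector $\psi_{T,o}$ measurably, and put $\psi_{T,o}=0$ if there is none. From the label of each vertex $y$, extract independent uniform signs $s_1(y),s_2(y),\dots$. Define
\[
f_i(T,x)=\sum_y s_i(y)\psi_{T,y}(x).
\]
Averaging over the signs and using mass transport gives $\E f_i=0$ and
\[
\ip{f_i}{f_j}=\delta_{ij}\,\E\|\psi_{T,o}\|^2,\qquad
\ip{f_i}{X_\infty f_j}=\delta_{ij}\,\E\ip{\psi_{T,o}}{X_T\psi_{T,o}}.
\]
This proves the first claim. If $X$ is local and $a<\rho(X)$, then some finite ball witnesses the inequality $\max\sigma(X_T)>a$, and this ball has positive probability.
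\end{proof}

\section{Main result}\label{sec:main}

Most of our work goes into the following statement: positivity on trees passes to the random graph, up to a local correction of bounded rank.

\begin{theorem}\label{thm:rank}
Let $H$ be a symmetric local kernel with $H_T\succeq\delta_0>0$ for all admissible $T$, and let $G\sim\mathcal G(n,p)$. For every $\eta>0$ there are local functions $f_1,\dots,f_m$, independent of $n$, such that a.a.s.
\[
H_G+\frac1n\sum_{i=1}^m f_if_i^*\succeq-\eta .
\]
\end{theorem}

From it we deduce the main result. We allow a multiple of the all-ones matrix, so as to include centered adjacency matrices.

\begin{theorem}[Spectral gap]\label{thm:main}
Let $X$ be a symmetric local kernel, $\gamma\in\R$ and $G\sim\mathcal G(n,p)$. Put
\[
Q_G=X_G+\frac\gamma n\1\1^*,\qquad Q_\infty=X_\infty+\gamma\1\1^* .
\]
\begin{enumerate}
\item[(i)] For every fixed $j$, $\lambda_j(Q_G)\to\lambda_j(Q_\infty)$ in probability.
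\item[(ii)] $\lambda_j(Q_\infty)$ decreases to $\rho(X)$ as $j\to\infty$.
\item[(iii)] $\sigma(X_G)\to\sigma(X_\infty)$ in probability, in the Hausdorff distance.
\end{enumerate}
\end{theorem}

\begin{remark}
Part (i), applied to $X^*X$, gives $\|X_G\|\to\|X_\infty\|$ for every local kernel, symmetric or not. Thus the typed configuration model converges strongly. The theorem gives no rate, and in the regular case the results of \cite{HMY} are much finer.
\end{remark}

\begin{proof}
By \eqref{eq:lln2} and the density of local functions, $\lambda_j(Q_G)\ge\lambda_j(Q_\infty)-o(1)$ in probability. By Lemma~\ref{lem:signs}, $\lambda_j(Q_\infty)\ge\rho:=\rho(X)$ for all $j$.

Fix $\eta>0$ and apply Theorem~\ref{thm:rank} to $H=\rho+\eta-X$. With $P=n^{-1}\sum f_if_i^*$, a.a.s.
\begin{equation}\label{eq:star}
\rho+3\eta-X_G+P\succeq\eta .
\end{equation}
Hence $\lambda_{m+2}(Q_G)\le\rho+2\eta$. Together with the two lower bounds, this proves (ii).

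For (i), work on the event \eqref{eq:star}. Let $\phi$ be a unit eigenvector of $Q_G$ with eigenvalue $\lambda\ge\rho+3\eta$. Then
\[
\phi=(\lambda-X_G+P)^{-1}\Big(P+\frac\gamma n\1\1^*\Big)\phi .
\]
The matrix being inverted has its spectrum in a fixed compact interval of $(0,\infty)$. So for any $\xi>0$ its inverse is within $\xi$ of a polynomial in $X_G$ and $P$, with bounded degree and bounded coefficients. Put $f_0=\1$. It follows that $\phi$ is within $O(\xi)$ of a linear combination, with bounded coefficients, of the vectors $n^{-1/2}X_G^af_i$, where $0\le i\le m$ and $a\le a_0(\xi)$. These vectors come from a fixed finite family of local functions.

Now suppose that $\lambda_j(Q_G)\ge\rho+3\eta$. Approximate the top $j$ eigenvectors in this way, and form the same linear combinations $g_1,\dots,g_j$ in $\cH$. By \eqref{eq:lln2},
\[
\ip{g_a}{g_b}=\delta_{ab}+O(\xi)+o(1),\qquad
\ip{g_a}{Q_\infty g_b}=\lambda_a(Q_G)\delta_{ab}+O(\xi)+o(1).
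\]
For small $\xi$ this gives $\lambda_j(Q_G)\le\lambda_j(Q_\infty)+\eta$. In either case $\lambda_j(Q_G)\le\lambda_j(Q_\infty)+3\eta$ a.a.s., which proves (i).

Finally, apply (i) to the kernel $-(X-z)^2$. This gives $\dist(z,\sigma(X_G))\to\dist(z,\sigma(X_\infty))$ for each real $z$. These functions of $z$ are $1$-Lipschitz and the spectra are uniformly bounded, so (iii) follows.
\end{proof}

\section{Preliminaries}\label{sec:prelim}

\subsection{Conditioning on neighborhoods}

Write $\bar e$ for the partner of a half edge $e$ in $G$. Let $t_0(e)$ consist of the port of $e$ and the type of its vertex. Let $t_{j+1}(e)$ consist of $t_0(e)$ and the list of the $t_j(\bar f)$, where $f$ runs over the other half edges at that vertex. The \emph{$h$-color} of $e$ is the pair $(t_h(e),t_h(\bar e))$, and the opposite color is the reversed pair. The $h$-color records the neighborhood of depth $h$ of the edge in the universal cover.

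\begin{lemma}\label{lem:refine}
Fix $h$. Given the $h$-colors of all half edges, $G$ is uniform among the matchings that pair opposite $h$-colors. Each such matching is a configuration with the same $h$-colors. For some $\kappa>0$, a.a.s.\ every $h$-color that occurs is carried by at least $\kappa n$ half edges.
\end{lemma}

\begin{proof}
Let $e\mapsto e'$ pair opposite $h$-colors. Since $t_h$ determines $t_j$ for $j\le h$, we have $t_j(e')=t_j(\bar e)$ for these $j$. The case $j=0$ shows that the new matching is a configuration. By induction on $j$, it has the same function $t_j$ as $G$ for every $j\le h$, and so it has the same $h$-colors. This proves the first two claims. The last follows from \eqref{eq:lln}, since there are finitely many $h$-colors and each has positive probability in $T$.
\end{proof}

\subsection{The Bethe operator}

For an $r\times r$ matrix $w$ with $\|w\|<1$, put
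\[
\Lambda(w)=\begin{pmatrix}0&w\\ w^*&0\end{pmatrix},\qquad \Theta(w)=(I+\Lambda(w))^{-1}-I .
\]
The two diagonal blocks of $\Theta(w)$ are positive semidefinite. Let $F$ be a graph with weights $w_{uv}=w_{vu}^*$ on its oriented edges. Its \emph{Bethe operator} $\B_F=\B_F(w)$ is defined by
\[
\ip\phi{\B_F\phi}=\sum_v|\phi(v)|^2+\sum_{uv\in F}\binom{\phi(u)}{\phi(v)}^{\!*}\Theta(w_{uv})\binom{\phi(u)}{\phi(v)} .
\]
If the degrees are at most $\Delta$ and $\|w_{uv}\|\le1-\delta$, then $\|\B_F\|\le1+\Delta/\delta$.

\begin{lemma}\label{lem:bethe}
If $F$ is a finite forest, then $\B_F\succ0$. The block $\B_F^{-1}(x,y)$ is the product of the weights along the path from $x$ to $y$. In particular it is $I$ if $x=y$, and it is $0$ if there is no path. If $F$ is finite and each component has at most one cycle, then $\B_F\succeq0$.
\end{lemma}

\begin{proof}
Root a tree at $x$, and write each edge as $uv$ with $u$ the parent. Completing squares gives
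\[
\ip\phi{\B_F\phi}=|\phi(x)|^2+\sum_{uv}\big|(I-w_{uv}^*w_{uv})^{-1/2}\big(\phi(v)-w_{uv}^*\phi(u)\big)\big|^2 .
\]
So $\B_F^{-1}$ is the covariance of the Gaussian field in which $\phi(x)$ is standard and $\phi(v)$ equals $w_{uv}^*\phi(u)$ plus independent noise. This gives the product formula.

Now let $F$ be connected with one cycle. Delete an edge $uv$ of the cycle, take $J$ copies of the resulting tree, and join $u$ in each copy to $v$ in the next with weight $w_{uv}$. The result is a tree. Repeating $\phi$ on every copy gives $J\ip\phi{\B_F\phi}+O(1)\ge0$. Let $J\to\infty$.
\end{proof}

\subsection{Small sets}

\begin{lemma}\label{lem:small}
For every $\eta\in(0,1)$ there is $\eps_1>0$ such that a.a.s.\ the following holds. For all weights of norm less than $1$, and all $\phi$ supported on at most $\eps_1n$ vertices,
\[
\ip\phi{\B_G\phi}\ge-\eta\|\phi\|^2 .
\]
\end{lemma}

\begin{proof}
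Let $s\le\eps_1n$ and $j=\lfloor(1+\eta)s\rfloor+1$. A given set of $s$ vertices spans at least $j$ edges with probability at most $\binom{\Delta^2s^2}{j}(C/n)^j$. Summing over all sets gives at most
\[
\sum_{s\le\eps_1n}\big(C'(s/n)^\eta\big)^s,
\]
which is $o(1)$ if $\eps_1$ is small. So a.a.s.\ every set of $s\le\eps_1n$ vertices spans at most $(1+\eta)s$ edges.

Let $S$ be the support of $\phi$. By the fractional form of Hall's theorem, each edge inside $S$ can divide a mass $1/(1+\eta)$ between its endpoints so that no vertex receives more than $1$. The resulting substochastic matrix is a convex combination of partial matchings between edges and incident vertices. In such a matching, the matched edges form a graph with at most one cycle in each component. We thus obtain a random graph $F$ of this kind which contains each edge inside $S$ with probability exactly $1/(1+\eta)$.

Edges leaving $S$ contribute nonnegatively to $\ip\phi{\B_G\phi}$. Therefore, by Lemma~\ref{lem:bethe},
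\[
\ip\phi{\B_G\phi}\ge(1+\eta)\,\E_F\ip\phi{\B_F\phi}-\eta\|\phi\|^2\ge-\eta\|\phi\|^2.\qedhere
\]
\end{proof}

We combine this lemma with the IMS localization formula. Given a set $V_0$ of vertices and $\varrho\ge1$, put
\[
\vartheta(x)=\frac\pi2\min\{1,\dist(x,V_0)/\varrho\},\qquad \chi_1=\cos\vartheta,\qquad\chi_2=\sin\vartheta .
\]
Then $\chi_1$ is supported within distance $\varrho$ of $V_0$, and $\chi_2$ vanishes on $V_0$. The entries of $\chi_1H\chi_1+\chi_2H\chi_2$ are $H(x,y)\cos(\vartheta(x)-\vartheta(y))$. So if $H$ has bounded range and bounded entries, then both on $G$ and on $\cH$,
\begin{equation}\label{eq:ims}
\|H-\chi_1H\chi_1-\chi_2H\chi_2\|\le C/\varrho^2 .
\end{equation}

\section{Proof of Theorem~\ref{thm:rank}}\label{sec:proof}

\subsection{Outline}

We first write $H$ in terms of a Bethe operator, whose weights we may take to depend only on $h$-colors. We then insert the edges of $G$ in random order, refusing those that would close a short cycle, and follow the potential $\Tr M^{-k}$ of the current matrix $M$.

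The advantage of the Bethe operator is that the diagonal blocks of its inverse equal $I$ on every forest. As a result, the first-order change in the potential involves only a resolvent block between the two endpoints of the new edge. These endpoints are essentially independent, so the mean of this block is a quadratic expression in a few explicit vectors. We cancel it by adding a small positive matrix at each step. These additions produce the correction in Theorem~\ref{thm:rank}.

We stop shortly before the end, and restore the missing edges using Lemma~\ref{lem:small}.

\subsection{Matrix decomposition}

\begin{lemma}\label{lem:factor}
Let $H$ be a symmetric kernel with $H_T\succeq\delta_0>0$ for every (or almost every) admissible $T$. There are $\delta>0$, a rectangular kernel $Y$, and measurable, isomorphism-invariant weights $w$ such that, on every (or almost every) $T$,
\[
H_T=Y_T^*\,\B_T(w)\,Y_T,\qquad\|w_{uv}\|\le1-\delta,\qquad \B_F(w)\succeq\delta\ \text{ for all finite subtrees }F.
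\]
If $H$ is local, then $w$ and the entries of $Y$ are uniform limits of functions of finite neighborhoods.
\end{lemma}

\begin{proof}
We first reduce to range one. Let $H$ have range $R\ge1$, and let $\Pi$ be the set of words of length at most $R$ in $\{1,\dots,\Delta\}$. Call $\omega\in\Pi$ \emph{valid} at $x$ if following these ports from $x$ traces a non-backtracking path, and denote its endpoint by $x\omega$.

Consider fields $\Phi(x)=(\Phi_\omega(x))_{\omega\in\Pi}$ with $\Phi_\omega(x)\in\R^r$. Define a local kernel $S$ by $(S\phi)_\omega(x)=\phi(x\omega)$ for valid $\omega$, and $(S\phi)_\omega(x)=0$ otherwise. The \emph{defects} of $\Phi$ are the vectors $\Phi_{i\omega}(x)-\Phi_\omega(xi)$ for valid words $i\omega$, and the vectors $\Phi_\omega(x)$ for invalid $\omega$. Let $\mathcal D(\Phi)$ be the sum of their squared norms. The quadratic form
\[
\sum_x\sum_{\omega\text{ valid}}\ip{\Phi_\emptyset(x)}{H(x,x\omega)\Phi_\omega(x)}+L_0\mathcal D(\Phi)
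\]
defines a symmetric kernel $H^\sharp$ of range one, and $S^*H^\sharp S=H$.

Put $\phi=\Phi_\emptyset$ and $\Psi=\Phi-S\phi$. Each entry of $\Psi$ is a sum of at most $R$ defects, and each defect is used a bounded number of times. So $\|\Psi\|^2\le C\mathcal D(\Phi)$, and the form is at least
\[
\delta_0\|\phi\|^2-C\|\phi\|\|\Psi\|+L_0\|\Psi\|^2/C .
\]
For large $L_0$ we conclude that $a\preceq H^\sharp\preceq b$ with constants $b\ge a>0$.

Let $Z=(H^\sharp)^{-1}$, let $Z_0$ be its block diagonal part, and put $\Gamma=Z_0^{-1/2}ZZ_0^{-1/2}$. Then $\Gamma(x,x)=I$ and $\delta\preceq\Gamma\preceq1/\delta$, where $\delta=a/b$. For adjacent $u,v$ set $w_{uv}=\Gamma(u,v)$. Compressing $\Gamma$ to $\{u,v\}$ gives $\|w_{uv}\|\le1-\delta$.

The Schur complement $Z-Z(\cdot,v)Z(v,v)^{-1}Z(v,\cdot)$ is the inverse of the restriction of $H^\sharp$ to $T\setminus\{v\}$. It therefore vanishes between different components of $T\setminus\{v\}$. Thus $\Gamma(x,y)=\Gamma(x,v)\Gamma(v,y)$ whenever $v$ lies between $x$ and $y$, and $\Gamma(x,y)$ is the product of the weights along the path.

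By Lemma~\ref{lem:bethe}, $\B_F(w)$ is the inverse of the compression of $\Gamma$ to $F$. This gives $\B_F(w)\succeq\delta$. Taking $F$ large shows that $\B_T(w)\Gamma=I$, entry by entry. Hence $H^\sharp=Z_0^{-1/2}\B_T(w)Z_0^{-1/2}$, and we take $Y=Z_0^{-1/2}S$.

If $H$ is local, so is $H^\sharp$. The operator $Z$ is a norm limit of polynomials in $H^\sharp$, uniformly in $T$, and the last claim follows.
\end{proof}

\subsection{Adding one edge}\label{sec:one}

In this subsection and the next we make the following assumptions.
\begin{itemize}
\item Each of the $n$ vertices carries at most $\Delta$ colored half edges, and each of a bounded number of colors occurs at least $\kappa n$ times. The graph $G$ is a uniform configuration.
\item An edge leaving $u$ by a half edge of color $c$ has weight $w_{uv}=w_c$, where $w_{\bar c}=w_c^*$ and $\|w_c\|\le1-\delta$.
\item $\B_F\succeq\delta$ for every forest $F$ contained in a configuration.
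\end{itemize}
Put $K=1+\Delta/\delta$, $\theta=1-\delta/K$ and $\ell=\lfloor\frac18\log_\Delta n\rfloor$. Fix $\beta\in(0,\frac14]$ with $\theta^\ell=O(n^{-\beta})$, and let $k=\lceil6/\beta\rceil$. Constants denoted by $C$ do not depend on $n$, and $n$ is assumed large.

\begin{lemma}\label{lem:step}
Let $\cE$ be a subgraph of a configuration, with no cycle of length at most $2\ell+2$. Let $M=\B_\cE+P$, where $P$ is symmetric with entries $O(1/n)$. Suppose that $M\succ0$ and that $Z=M^{-1}$ satisfies $\Tr Z^k\le n^2$.

Let $u,v$ be at distance more than $2\ell+2$ in $\cE$, and let $M'$ be obtained from $M$ by adding an edge $uv$ of weight $w_c$. Then $M'\succ0$, and
\[
\Tr M'^{-k}\le\Tr Z^k+2k\Tr\big(w_c^*Z^{k+1}(u,v)\big)+C\big(\Tr Z^k(u,u)+\Tr Z^k(v,v)\big).
\]
\end{lemma}

\begin{proof}
Let $U$ be the isometric embedding of the $2r$ coordinates at $u$ and $v$. Then $M'=M+U\Theta U^*$ with $\Theta=\Theta(w_c)$. Note that $\|Z\|\le n^{2/k}\le n^{\beta/3}$.

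Let $F$ consist of the edges of $\cE$ that have an endpoint within distance $\ell$ of $u$ or $v$. It is a forest in which $u$ and $v$ lie in different components. So $\delta\preceq\B_F\preceq K$, and $U^*\B_F^{-1}U=I$ by Lemma~\ref{lem:bethe}. Put
\[
g=\frac1K\sum_{j<\ell}(I-\B_F/K)^jU .
\]
Then $\|g\|\le1/\delta$, $\|\B_Fg-U\|\le\theta^\ell$ and $\|U^*g-I\|\le\theta^\ell/\delta$.

The columns of $g$ are supported within distance $\ell$ of $\{u,v\}$, hence on $O(n^{1/8})$ vertices. Therefore $\B_\cE g=\B_Fg$ and $\|Pg\|=O(n^{-1/4})$. It follows that $Mg=U+O(n^{-\beta})$ in norm. Multiplying by $Z$ gives
\begin{equation}\label{eq:local}
\|ZU\|\le C,\qquad A:=U^*ZU=I+O(n^{-2\beta/3}).
\end{equation}

We have $I+\Theta=(I+\Lambda(w_c))^{-1}\succeq\frac12$. By \eqref{eq:local}, $I+A^{1/2}\Theta A^{1/2}\succ0$, which is equivalent to $M'\succ0$. The Woodbury formula gives
\[
M'^{-1}=Z+ZU\Lambda U^*Z,\qquad \Lambda=-\Theta(I+A\Theta)^{-1}=\Lambda(w_c)+O(n^{-2\beta/3}).
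\]

We expand the trace of the $k$th power. Put $\mu_b=\Tr U^*Z^bU$. The terms with one factor $\Lambda$ sum to
\[
k\Tr(\Lambda U^*Z^{k+1}U)=2k\Tr\big(w_c^*Z^{k+1}(u,v)\big)+O(n^{-2\beta/3}\mu_{k+1}).
\]
The error is $O(\mu_k)$, because $\mu_{k+1}\le\|Z\|\mu_k$.

A term with $m\ge2$ factors $\Lambda$ has the form $\Tr\prod_{i=1}^m(\Lambda U^*Z^{b_i}U)$, where $b_i\ge2$ and $\sum b_i=k+m$. The $\mu_b$ are the moments of a positive measure on $(0,\infty)$, so $\mu_b\mu_{b'}\le\mu_2\mu_{b+b'-2}$ for $b,b'\ge2$. The term is therefore at most
\[
C\prod_i\mu_{b_i}\le C\mu_2^{m-1}\mu_{k-m+2}.
\]
Here $\mu_2\le C$ by \eqref{eq:local}. Also $\mu_{k-m+2}\le\|M\|^{m-2}\mu_k\le C\mu_k$. So all of these terms are $O(\mu_k)$.
\end{proof}

\subsection{Expectation bounds}

List the edges of $G$ in increasing order of their labels. A half edge is \emph{free at step $s$} if it belongs to none of the first $s$ edges. Let $N_{s,c}$ be the $nr\times r$ matrix whose block at $v$ is $I_r$ times the number of half edges of color $c$ at $v$ that are free at step $s$.

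Starting from the empty graph $\cE_0$, we \emph{accept} edge number $s+1$ if its endpoints are at distance more than $2\ell+2$ in $\cE_s$. Let $\cE_{s+1}$ be the graph of edges accepted so far. It has no cycle of length at most $2\ell+2$.

\begin{proposition}\label{prop:flow}
Fix $\eps\in(0,1)$, and put $\eps_0=\eps\kappa/2$ and $L=4/\eps_0^2$. Let $s_*$ be the number of edges with label at most $1-\eps$. Then a.a.s.\ all but $o(n)$ of the first $s_*$ edges are accepted, and
\[
\B_{\cE_{s_*}}+P_{s_*}\succ0,\qquad\text{where}\quad P_s=\frac L{n^2}\sum_{t<s}\sum_cN_{t,c}N_{t,c}^* .
\]
\end{proposition}

\begin{proof}
Put $M_s=\B_{\cE_s}+P_s$ and $\Phi_s=\Tr M_s^{-k}$. There are at most $\Delta n$ steps, so the entries of $P_s$ are $O(1/n)$. Let $\tau$ be the first step at which either $\Phi_s>n^2$ or some color has fewer than $\eps_0n$ free half edges.

Let $s<\tau$, and assume inductively that $M_s\succ0$. Put $M=\B_{\cE_s}+P_{s+1}\succeq M_s$ and $Z=M^{-1}$. The function $M\mapsto\Tr M^{-k}$ is convex, so it lies above its tangent at $M$. This gives
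\begin{equation}\label{eq:convex}
\Tr Z^k+\frac{kL}{n^2}\sum_c\Tr N_{s,c}^*Z^{k+1}N_{s,c}\le\Phi_s .
\end{equation}
In particular, Lemma~\ref{lem:step} applies to $M$. If the next edge is accepted then $M_{s+1}=M'$, and otherwise $M_{s+1}=M$. In both cases $M_{s+1}\succ0$.

Condition on the first $s$ edges. Orient the next edge at random, and condition also on the color $c$ of its first half edge. The edge is then a uniform pair $(e,f)$ of distinct free half edges, of colors $c$ and $\bar c$. There are at least $\eps_0^2n^2/2$ such pairs. Let $u,v$ be the vertices of $e,f$. Each of $e$ and $f$ is uniform in a set of size at least $\eps_0n$. So the last term in Lemma~\ref{lem:step} has expectation at most $(C/n)\Tr Z^k$.

For the middle term we use the Cauchy--Schwarz inequality in the form
\begin{equation}\label{eq:cs}
2\big|\Tr(w_c^*V_1^*Z^{k+1}V_2)\big|\le\Tr V_1^*Z^{k+1}V_1+\Tr V_2^*Z^{k+1}V_2 ,
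\end{equation}
valid for any $nr\times r$ matrices $V_1,V_2$. Sum $2\Tr(w_c^*Z^{k+1}(u,v))$ over \emph{all} pairs of free half edges of colors $c,\bar c$, including pairs with $e=f$. The result is
\[
2\Tr\big(w_c^*N_{s,c}^*Z^{k+1}N_{s,\bar c}\big)\le2\sum_{c'}\Tr N_{s,c'}^*Z^{k+1}N_{s,c'} .
\]
From this sum we must remove the pairs at distance at most $2\ell+2$. Each half edge lies in $O(n^{1/4})$ such pairs. By \eqref{eq:cs} again, their total contribution is at most
\[
Cn^{1/4}\Tr Z^{k+1}\le Cn^{1/2}\Tr Z^k
\]
in absolute value.

Dividing by the number of pairs and then using \eqref{eq:convex}, we obtain
\[
\E[\Phi_{s+1}\mid\text{first $s$ edges}]\le\Big(1+\frac Cn\Big)\Tr Z^k+\frac{kL}{n^2}\sum_c\Tr N_{s,c}^*Z^{k+1}N_{s,c}\le\Big(1+\frac Cn\Big)\Phi_s .
\]
Since $\Phi_0=rn$, it follows that $\E\Phi_\tau\le Cn$. By Markov's inequality, $\Phi_\tau\le n^2$ with probability $1-O(1/n)$.

By the law of large numbers, a.a.s.\ every color has more than $\eps_0n$ free half edges at step $s_*$. On these two events $\tau>s_*$, so $M_{s_*}\succ0$. Finally, each step before $\tau$ is refused with conditional probability $O(n^{-3/4})$. The expected number of such refusals is therefore $O(n^{1/4})$.
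\end{proof}

\subsection{Finishing the proof of Theorem~\ref{thm:rank}}

Apply Lemma~\ref{lem:factor}. Replace $Y$ and $w$ by local approximations $Y'$ and $w'$, where $Y'$ has the same range as $Y$ and $w'_{vu}=(w'_{uv})^*$. If the approximation is close enough, then $\|H_G-Y_G'^*\B_G(w')Y'_G\|$ is as small as we wish. Moreover, $w'$ satisfies the two bounds of the lemma with $\delta/2$ in place of $\delta$.

The kernel $Y'^*$ is bounded and maps local functions to local functions. So it is enough to prove the conclusion of the theorem for $\B_G=\B_G(w')$.

Choose $h$ so that $w'$ is a function of the $h$-color, and condition on the $h$-colors. A forest in a configuration lifts to the universal cover. Hence, by Lemma~\ref{lem:refine}, the assumptions of Section~\ref{sec:one} hold a.a.s., with the $h$-colors as colors.

Fix $\eta\in(0,1)$, and take $\eps_1$ from Lemma~\ref{lem:small}. Choose $\varrho$ so that the error in \eqref{eq:ims} is at most $\eta$. Then choose $\eps\in(0,1)$ with $2\eps\Delta^{\varrho+2}\le\eps_1$. Apply Proposition~\ref{prop:flow}, and write $\cE=\cE_{s_*}$.

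We first replace $P_{s_*}$ by a matrix of bounded rank. Let $N_c(t)$ be defined like $N_{s,c}$, but counting the half edges on edges with label at least $t$. Its columns are local functions. Fix $\xi>0$, and let $t(s)$ be the label of edge $s+1$, rounded down to a multiple of $\xi$. Then a.a.s.\ $\|N_{s,c}-N_c(t(s))\|^2\le C\xi n$ for all $s$ and $c$. Using $VV^*\preceq2V'V'^*+2\|V-V'\|^2$, we get
\[
P_{s_*}\preceq\frac{2L\Delta}n\sum_{t\in\xi\mathbb Z\cap[0,1]}\ \sum_cN_c(t)N_c(t)^*+CL\xi .
\]
Taking $\xi$ small, we obtain local functions $g_1,\dots,g_m$ such that a.a.s.
\begin{equation}\label{eq:almost}
\B_\cE+\frac1n\sum_i g_ig_i^*\succeq-\eta .
\end{equation}

We now restore the missing edges. Let $V_0$ be the set of endpoints of the edges of $G$ that are not in $\cE$. Then a.a.s.\ $|V_0|\le2\eps\Delta n$, so the cutoff $\chi_1$ is supported on at most $\eps_1n$ vertices. Lemma~\ref{lem:small} gives $\chi_1\B_G\chi_1\succeq-\eta\chi_1^2$. Since $\chi_2$ vanishes on $V_0$, we have $\chi_2\B_G\chi_2=\chi_2\B_\cE\chi_2$. Hence \eqref{eq:ims} and \eqref{eq:almost} give
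\[
\B_G+\frac1n\sum_i(\chi_2g_i)(\chi_2g_i)^*\succeq-2\eta .
\]

Let $\chi_2^\circ$ be defined like $\chi_2$, but using only the edges with label above $1-\eps$. It is a local function. It agrees with $\chi_2$ except at $o(n)$ vertices, because only $o(n)$ of the first $s_*$ edges were refused. So the local functions $f_i=\sqrt2\,\chi_2^\circ g_i$ satisfy $\B_G+n^{-1}\sum f_if_i^*\succeq-3\eta$ a.a.s. Since $\eta$ was arbitrary, this proves Theorem~\ref{thm:rank}. \qed

\section{Application: Semidefinite programs}\label{sec:sdp}

For a symmetric $n\times n$ matrix $Q$, the standard relaxation of maximizing $x^*Qx$ over $x\in\{\pm1\}^n$ is
\[
\SDP(Q)=\max\{\Tr(QW):W\succeq0,\ W_{vv}=1\text{ for all }v\}.
\]
Taking $Q=-A$, where $A$ is the adjacency matrix, gives the max-cut relaxation up to normalization. A kernel of range two on a bipartite graph of variables and clauses gives the relaxation of not-all-equal 3-SAT. For regular instances, the limiting value of the latter was found in \cite{DMOSS}. For models built from lifts, the limiting value was found in \cite{MOSW}.

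Let $X$ be a symmetric local kernel of size one, and define $Q_G$ and $Q_\infty$ as in Theorem~\ref{thm:main}. Letting $Q_\infty$ act on each coordinate separately, put
\[
\val=\sup\big\{\ip f{Q_\infty f}:\ m\ge1,\ f:\Omega\to\R^m,\ |f|=1\text{ almost surely}\big\}.
\]
A local function $f$ of this kind is a \emph{local algorithm}. Each vertex computes a unit vector from its labeled neighborhood, and the Gram matrix of these vectors is feasible for the SDP.

\begin{theorem}\label{thm:sdp}
For $G\sim\mathcal G(n,p)$, we have $n^{-1}\SDP(Q_G)\to\val$ in probability. For each $\eps>0$, some local algorithm a.a.s.\ comes within $\eps n$ of the optimum.
\end{theorem}

\begin{proof}
A unit-valued function can be approximated in $L^2$ by unit-valued local functions. So \eqref{eq:lln2} shows that local algorithms achieve $n(\val-\eps)$ for each $\eps>0$. It remains to prove the upper bound. Fix $\eps>0$.

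\smallskip\noindent\emph{Step 1: a certificate on the tree.}
We find a bounded function $D$ of the unlabeled rooted tree such that
\begin{equation}\label{eq:dual}
D\succeq Q_\infty\ \text{ on }\cH,\qquad \E D\le\val+\eps .
\end{equation}
For a square-integrable $f:\Omega\to\R^m$, let $g_f$ be the conditional expectation of $|f|^2$ given the unlabeled tree. The pairs $(\ip f{Q_\infty f},g_f)$ form a convex cone in $\R\times L^1$, as one sees by concatenating functions. Let $b>\|Q_\infty\|$. The ball $\|D\|_\infty\le b$ is weak-$*$ compact, so Sion's minimax theorem \cite{Sion} gives
\[
\sup_f\big\{\ip f{Q_\infty f}-b\,\E|g_f-1|\big\}=\min_{\|D\|_\infty\le b}\ \sup_f\big\{\E D-\ip f{(D-Q_\infty)f}\big\}.
\]
The inner supremum on the right is $\E D$ if $D\succeq Q_\infty$, and is infinite otherwise. So it suffices to bound the left side by $\val+\eps$ for large $b$.

Taking $f=1$ shows that the left side is at least $-\|Q_\infty\|$. Also $\ip f{Q_\infty f}\le\|Q_\infty\|(1+\E|g_f-1|)$. Hence a nearly optimal $f$ has $\E|g_f-1|=O(1/b)$.

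Split each label into $J$ independent labels, and let $f^{(i)}$ be $f$ evaluated with the $i$th set of labels. Put $f'=J^{-1/2}(f^{(1)},\dots,f^{(J)})$. Then $\ip{f'}{Q_\infty f'}=\ip f{Q_\infty f}$, and $|f'|^2\to g_f$ in $L^1$ as $J\to\infty$. For large $J$, normalizing $f'$ to unit length thus moves it by $O(b^{-1/2})$ in $L^2$. So $\ip f{Q_\infty f}\le\val+O(b^{-1/2})$, and \eqref{eq:dual} follows.

\smallskip\noindent\emph{Step 2: a local certificate.}
The function $D$ need not be local. Consider the kernel $H=D+\eps-X$, which satisfies $H_\infty\succeq\gamma\1\1^*+\eps$. Lemma~\ref{lem:signs}, applied to $-H$, shows that $H_T\succeq\eps$ almost surely. So Lemma~\ref{lem:factor} gives $H=Y^*\B(w)Y$.

Approximate $Y$ and $w$ in probability by local $Y'$ and $w'$, keeping the range, the bounds, and the relation $w'_{vu}=(w'_{uv})^*$. This can be done by taking conditional expectations given a large ball and then symmetrizing the weights. The local kernels $H'=Y'^*\B(w')Y'$ have uniformly bounded range and entries, and their entries converge in probability to those of $H$. We claim that, for a sufficiently good approximation,
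\begin{equation}\label{eq:localdual}
H'_\infty\succeq\gamma\1\1^*-4\eps .
\end{equation}

First, there is $\eps_2>0$, independent of the approximation, such that
\[
\ip f{H'_\infty f}\ge-\eps\|f\|^2
\]
whenever $f$ vanishes outside an event of probability $\eps_2$. To see this, approximate $f$ by local functions that vanish outside events of probability $2\eps_2$. For such a function, $Y'_Gf$ is a.a.s.\ supported on $O(\eps_2n)$ vertices of $G$. Lemma~\ref{lem:small} and \eqref{eq:lln2} then give the inequality.

Next, fix $\varrho$ so that the error in \eqref{eq:ims} is at most $\eps$. Let $V_0$ be the set of $x\in T$ such that $|H'(x,y)-H(x,y)|>\xi$ for some $y$. Here $\xi>0$ is small enough that $\|\chi_2(H'_\infty-H_\infty)\chi_2\|\le\eps$. As the approximation improves, the probability that $o\in V_0$ tends to zero. By mass transport, so does the probability that $\chi_1(o)\ne0$. Eventually, therefore,
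\[
\chi_1H'_\infty\chi_1\succeq-\eps,\qquad
\chi_2H'_\infty\chi_2\succeq\gamma(\chi_2\1)(\chi_2\1)^*-\eps\succeq\gamma\1\1^*-2\eps .
\]
With \eqref{eq:ims}, this proves \eqref{eq:localdual}.

\smallskip\noindent\emph{Step 3: transfer to the graph.}
By \eqref{eq:localdual} and Theorem~\ref{thm:main}, a.a.s.\ $\frac\gamma n\1\1^*-H'_G\preceq5\eps$. Let $S=X+H'$, a local kernel. Every feasible $W$ has $\Tr W=n$ and $|W_{uv}|\le1$. Therefore
\[
\Tr(Q_GW)\le\Tr(S_GW)+5\eps n\le\sum_v\Big(S(\tilde v,\tilde v)+\sum_{y\ne\tilde v}|S(\tilde v,y)|\Big)+5\eps n ,
\]
where the inner sum is over the universal cover. As the approximation improves, the entries of $S$ converge boundedly in probability to those of the diagonal kernel $D+\eps$. So by \eqref{eq:lln} and \eqref{eq:dual}, the right side is a.a.s.\ at most $n(\val+8\eps)$.
\end{proof}

\section{Application: Community detection}\label{sec:comm}

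\subsection{The stochastic block model}

Fix proportions $\pi_1,\dots,\pi_q>0$ with sum $1$, and a symmetric nonnegative matrix $(a_{ij})$. Divide $n$ vertices into blocks of sizes $(\pi_i+o(1))n$. Join two vertices in blocks $i$ and $j$ independently with probability $a_{ij}/n$. The case $q=1$ is the Erd\H{o}s--R\'enyi graph.

The local limit is a Galton--Watson tree $T$. Its root lies in block $i$ with probability $\pi_i$, and a vertex in block $i$ has a Poisson number of children in block $j$, with mean $a_{ij}\pi_j$. We give $T$ independent labels as before.

\begin{corollary}\label{cor:sbm}
Let $A$ be the adjacency matrix of this graph, and let $s,\gamma\in\R$. Then, in probability,
\[
\frac1n\SDP\Big(sA+\frac\gamma n\1\1^*\Big)\longrightarrow\sup_f\Big\{s\,\E\sum_{y\sim o}\ip{f(T,o)}{f(T,y)}+\gamma|\E f|^2\Big\}.
\]
The supremum is over unit-vector-valued functions of the rooted tree, its blocks and its labels. For $q=1$ and every $\eps>0$, some local algorithm a.a.s.\ comes within $\eps n$ of the optimum.
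\end{corollary}

\begin{proof}
The lower bound, attained by local functions $f$, follows from local convergence and the uniform integrability of the degrees.

For the upper bound, delete every edge that meets a vertex of degree greater than $\Delta$. A.a.s.\ this removes at most $\eps_\Delta n$ edges, where $\eps_\Delta\to0$ as $\Delta\to\infty$. It changes the SDP by at most $2|s|\eps_\Delta n$.

Let the type of a vertex consist of its block and its number of remaining neighbors in each block. A half edge from block $i$ to block $j$ gets the color $(i,j)$, whose opposite is $(j,i)$. Replacing the trimmed graph by another simple graph with the same types changes neither the deleted edges nor the probability. So, given the types, the trimmed graph is a typed configuration model conditioned to be simple. The frequency of each possible type converges in probability to a positive limit. Hence Theorem~\ref{thm:sdp} applies.

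The limit tree of the trimmed graph is the component of the root in the tree obtained by trimming $T$ in the same way. Its ports can be generated from the labels. So each function allowed in Theorem~\ref{thm:sdp} gives a function allowed here, and the two objective values differ by $O(\eps_\Delta)$. Let $\Delta\to\infty$.
\end{proof}

For average degree $d$, the choice $s=1$, $\gamma=-d$ is the bisection relaxation of Montanari and Sen \cite{MS}. They found its value to leading order as $d\to\infty$, and Fan and Montanari \cite{FM} gave upper and lower bounds for fixed $d$. Corollary~\ref{cor:sbm} shows that the limit exists for every $d$ and that, on Erd\H{o}s--R\'enyi graphs, local algorithms attain it.

It also shows that the SDP values of a block model and of an Erd\H{o}s--R\'enyi graph differ by order $n$ exactly when the two suprema differ. This is a rigorous characterization of the transition studied by statistical physics methods in \cite{JMR}. The formula is variational, and we do not obtain a closed form.

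\subsection{Example: The frame model}

We end by recovering the regular case from Theorem~\ref{thm:main}. In the frame model of \cite{BDH}, each vertex of class $i$ has exactly $d_{ij}$ neighbors in class $j$. Assume that the frame is connected, and let $T$ be the universal cover. The functions that are constant on classes carry the eigenvalues of the matrix $(d_{ij})$. The following statement is not new for lifts or biregular graphs \cite{BC,BDH}; see also \cite{DRBM}.

\begin{corollary}
For every $\eps>0$, a.a.s.\ all other eigenvalues of the adjacency matrix lie within $\eps$ of $\sigma(A_T)$.
\end{corollary}

\begin{proof}
Let $f$ be a local function that has mean zero on each class. Given the underlying tree, the ports and labels at different places are independent. So $f(T,o)$ and $f(T,y)$ are uncorrelated once $y$ is far enough from $o$. For every polynomial $h$ this gives
\[
|\ip f{h(A_\infty)f}|\le C_f\max_{\sigma(A_T)}|h| .
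\]
Hence, on the orthogonal complement of the class functions, the spectrum of $A_\infty$ lies in $\sigma(A_T)$.

Let $j$ be the number of eigenvalues of $(d_{ij})$ outside $\sigma(A_T)$. We may assume that they are all more than $\eps$ away from it. Choose a polynomial $h$ with $h\le0$ on $\sigma(A_T)$, and $h\ge1$ at all points of $[-\Delta,\Delta]$ that are at least $\eps$ away from $\sigma(A_T)$. Then $\lambda_{j+1}(h(A_\infty))\le0$. By Theorem~\ref{thm:main}, a.a.s.\ $h(A_G)$ has at most $j$ eigenvalues that are at least $1$. The class functions account for all of them.
\end{proof}

For the $(d_1,d_2)$-biregular tree, $\max\sigma(A_T)=\sqrt{d_1-1}+\sqrt{d_2-1}$. This is the bound of \cite{BDH} on the second eigenvalue.

\appendix
\section{List of symbols}

\begin{tabular}{cp{0.78\textwidth}}
$\mathcal G(n,p)$ & typed configuration model, with degrees at most $\Delta$\\
$\Omega$, $\cH$ & labeled rooted trees, and their square-integrable functions\\
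$X_G$, $X_T$, $X_\infty$ & the kernel $X$ acting on the graph, on a tree, and on $\cH$\\
$\rho(X)$ & supremum of the spectra of $X_T$ over admissible trees\\
$\B_F(w)$ & Bethe operator of the graph $F$ with weights $w$\\
$\cE_s$ & graph of the edges accepted in the first $s$ steps\\
$N_{s,c}$ & counts of the free half edges of color $c$ at step $s$\\
$\chi_1,\chi_2$ & cutoffs near and away from a set $V_0$
\end{tabular}

\end{document}
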